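\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\cost}{cost}

\title{Approximating Matrix Rigidity in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many basic questions about a matrix ask how far it is from having a simple structure. A classical example is its rigidity, the least number of entries that must be changed to bring the rank down to $k$. Over a fixed finite field, this number can be approximated within a factor of $1+\eps$ in almost linear time. Over the reals, where the problem is known as $\ell_0$ low-rank approximation, the first approximation scheme was found by Cohen-Addad et al.\ in 2024. The degree of its running time grows with $k$ and $1/\eps$, which left open whether the real problem has an efficient scheme.

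We show that it does, by giving a randomized $(1+\eps)$-approximation for $m\times n$ matrices that uses $f(k,\eps)(mn)^{1+o(1)}$ operations. Our main tool is a sampling theorem for dense constraint satisfaction problems whose variables range over $\R^d$: a sample of $\mathrm{poly}(d/\eps)$ variables determines the optimum up to an additive error of $\eps$. Its proof uses Warren's bound on sign patterns, with which Gishboliner and Shapira obtained polynomial removal lemmas for semi-algebraic graph properties.
\end{abstract}

\section{Introduction}

How much of a large object has to be altered in order to give it a simple structure, and can we tell by looking at a small part of it? In extremal combinatorics this question leads to removal lemmas, and in the theory of algorithms it leads to approximation schemes for dense problems. Here the object is a real matrix and the structure is low rank. We write $\|A\|_0$ for the number of non-zero entries of a matrix or vector $A$.

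\begin{definition}
The {\em rank-$k$ rigidity} of $A\in\R^{m\times n}$, denoted $R_k(A)$, is the minimum of $\|A-B\|_0$ over all real matrices $B$ of rank at most $k$.
\end{definition}

This parameter has two well-known sources. Valiant \cite{Valiant} introduced it as a route to circuit lower bounds. In data analysis, finding the best $B$ is called $\ell_0$ low-rank approximation. It is the worst-case form of robust principal component analysis \cite{CLMW}, where a low-rank matrix has to be recovered after some of its entries were corrupted. Gillis and Vavasis \cite{GV} showed that computing $R_k(A)$ is NP-hard already for $k=1$, so one looks for approximations.

It helps to view the task as a constraint satisfaction problem (CSP). We must give each row a vector $u_i\in\R^k$ and each column a vector $v_j\in\R^k$, so that few of the equations $\langle u_i,v_j\rangle=A_{ij}$ fail. This CSP is dense, and dense CSPs over a {\em finite} domain are well understood. Their optimum can be estimated from a sample of constant size \cite{GGR,AE,AVKK}, and the additive error can often be made multiplicative \cite{KS}. Accordingly, the finite field version of our problem has an {\em efficient} approximation scheme, that is, one whose running time is $f(k,\eps)$ times a fixed polynomial. Ban et al.\ \cite{Ban} and Fomin et al.\ \cite{Fomin} gave such schemes, which even run in almost linear time.

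All of these algorithms try every possible value of a few sampled variables, which cannot be done over $\R$. For real matrices, Bringmann, Kolev and Woodruff \cite{BKW} obtained a $\mathrm{poly}(k)$-approximation in time $(mn)^{O(k)}$. Cohen-Addad, Fan, Ghoshal, Lee, de Mesmay, Newman and Wang \cite{CA} then found a $(1+\eps)$-approximation. To our knowledge theirs is the best result to date. Its running time is a polynomial whose degree grows with $k$ and $1/\eps$, and so it leaves open whether the real problem has an efficient scheme. We settle this problem.

\subsection{The case of multiplicative error}

Our main result is the following.

\begin{theorem}\label{thm:main}
There are a computable function $f$ and a randomized algorithm with the following property. Given $k\ge1$, $\eps>0$ and a rational $m\times n$ matrix $A$ whose entries have bit length at most $L$, the algorithm runs in time
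\[
f(k,\eps)\cdot(mn)^{1+o(1)}\cdot L^{O(1)}
\]
and outputs $U\in\R^{m\times k}$ and $V\in\R^{k\times n}$ with algebraic entries such that, with probability at least $2/3$,
\[
\|A-UV\|_0\le(1+\eps)R_k(A).
\]
The terms $o(1)$ and $O(1)$ do not depend on $k$ or $\eps$.
\end{theorem}

The dependence on $mn$ is optimal up to the $o(1)$ term. Since $\eps<1/(mn)$ forces an exact answer, $f$ cannot be polynomial in $1/\eps$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$. Our $f$ grows very quickly, and we have not tried to optimize it.

\subsection{The case of additive error}

Behind Theorem \ref{thm:main} is a result on arbitrary dense CSPs over the reals.

\begin{definition}
Let $r\ge2$ and $d,t,D\ge1$. An {\em $(r,d,t,D)$-instance} $I$ consists of a finite set $X$ of variables, a probability distribution $\mu$ on $X$, and a {\em payoff} $f_e:(\R^d)^r\to[0,1]$ for each $e\in X^r$. Each $f_e$ comes with $t$ real polynomials of degree at most $D$ whose signs determine its value. We require $f_e\equiv0$ if $e$ repeats a variable. The value of an assignment $x:X\to\R^d$ is
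\[
\val_I(x)=\E_{e\sim\mu^r}\,f_e\big(x(e_1),\dots,x(e_r)\big),
\]
and $\opt(I)$ is the largest value of an assignment.
\end{definition}

Different tuples may have unrelated polynomials. An {\em $s$-sample} of $I$ is obtained by drawing $v_1,\dots,v_s$ independently from $\mu$. It is the instance on $[s]$, with the uniform distribution, in which $(a_1,\dots,a_r)$ has the payoff and the polynomials of $(v_{a_1},\dots,v_{a_r})$.

\begin{theorem}\label{thm:csp}
There is an absolute constant $C$ such that the following holds. Let $I$ be an $(r,d,t,D)$-instance, let $0<\eps<1/2$, and put $\lambda=\ln(rdtD/\eps)$.
\begin{enumerate}
\item If $s\ge Cr^{12}d^6\lambda^3/\eps^8$, then an $s$-sample $J$ satisfies $|\opt(J)-\opt(I)|\le\eps$ with probability at least $9/10$.
\item Suppose that all coefficients and payoff values are rationals of bit length at most $L$, and that we can sample from $\mu$ and look up any $f_e$. Then an assignment of expected value at least $\opt(I)-\eps$ can be found in time $g(r,d,t,D,\eps)\,|X|\,(L+\log|X|)^{O(1)}$, where $g$ is computable.
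\end{enumerate}
\end{theorem}

We mention two consequences. Whether a matrix has rank at most $k$ or is far from it can be tested by reading $\mathrm{poly}(k/\eps)$ entries \cite{KrS,BLWZ}. These testers do not tell how far the matrix is, and our first consequence does.

The second concerns {\em semi-algebraic} graph properties. Such a property is given by a symmetric relation on $\R^d$ that is determined by the signs of $t$ polynomials of degree at most $D$. A graph has the property if its vertices can be mapped to $\R^d$ so that two vertices are adjacent exactly when their images are related. Gishboliner and Shapira \cite{GS} proved Alon's conjecture that every such property is testable with a sample of $\eps^{-c}$ vertices, where $c$ depends on the property. By a theorem of Carenini and Seth \cite{CS}, the distance to the property can then be estimated at a further polynomial cost. We get one exponent for all these properties, and a polynomial dependence on the dimension.

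\begin{theorem}\label{thm:apps}
Let $0<\eps<1/2$.
\begin{enumerate}
\item For every real $m\times n$ matrix $A$, a random submatrix with $O(k^6\eps^{-8}\log^3(k/\eps))$ rows and columns suffices to estimate $R_k(A)$ up to $\eps mn$, with probability at least $9/10$.
\item Let $\mathcal P$ be a semi-algebraic graph property with parameters $d,t,D$, and let $G$ be a graph on $n$ vertices. A sample of $O(d^6\eps^{-8}\log^3(dtD/\eps))$ vertices suffices to estimate the edit distance from $G$ to $\mathcal P$ up to $\eps n^2$, with probability at least $9/10$. If this distance is at least $\eps n^2$, then with probability at least $2/3$ the sample spans a graph that is not in $\mathcal P$.
\end{enumerate}
\end{theorem}

\subsection{Some remarks on the proofs}

Theorem \ref{thm:csp} uses one ingredient of the treatment of semi-algebraic properties in \cite{GS}, which rests on two facts. First, Warren's bound on sign patterns gives bounded VC-dimension, so a small set of representatives describes the whole graph although the points range over a continuum. Second, the property has what is called there the blowup quality: a graph rebuilt from representatives still has the property, so no repair is needed afterwards.

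In \cite{GS} the first fact is applied to the input graph, through the regularity lemma of Alon, Fischer and Newman \cite{AFN}. Our input is arbitrary and has no small partition. We apply the fact to the {\em assignments} instead. We place a few representatives in $\R^d$, and every variable takes a canonical best response to them. There is a continuum of placements, but Warren's bound and quantifier elimination show that they behave in few different ways on a sample. The block-by-block argument that produces a good placement is that of Goldreich, Goldwasser and Ron \cite{GGR}. The use of quantifier elimination to bound VC-dimension goes back to Goldberg and Jerrum \cite{GJ}.

We pass to a multiplicative error with an observation that resembles the second fact: replacing rows and columns by linear combinations of representative ones does not increase the rank. We split the matrix into at most $k^2$ blocks. On a block of area comparable to $R_k(A)$, an additive error is affordable. On a much larger block, rebuilding from representatives recovers a near-optimal solution exactly. The plan of correcting an additive approximation is due to Karpinski and Schudy \cite{KS}, and \cite{CA} combines it with a decomposition into layers. To find our layers quickly we repeatedly discard the columns that are already well explained, as in the clustering algorithm of \cite{KSS} and in \cite{Ban,Fomin}. The sampling in Lemma \ref{lem:reg} is modelled on cut and code sparsification \cite{FHHP,KPS}.

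\subsection{Organization}

Section \ref{sec:add} contains the proofs of Theorems \ref{thm:csp} and \ref{thm:apps}, and Section \ref{sec:mult} the proof of Theorem \ref{thm:main}. In each section we state the lemmas, deduce the theorem, and then prove the lemmas.

\section{Additive Approximation}\label{sec:add}

We use three known results. The second is the case of two quantifier blocks of Renegar's theorem. The third follows from symmetrization and Massart's lemma \cite[Chapter 26]{SB}.

\begin{lemma}[\cite{Warren,PR}]\label{lem:warren}
Any $N$ real polynomials of degree at most $D\ge1$ in $M$ variables realize at most $(50ND)^M$ sign vectors in $\{-,0,+\}^N$.
\end{lemma}

\begin{lemma}[\cite{Renegar}]\label{lem:qe}
Let $\Psi(x,y,z)$ be a Boolean combination of sign conditions on $N\ge2$ real polynomials of degree at most $D\ge2$, where $x\in\R^{k_1}$, $y\in\R^{k_2}$ and $z\in\R^M$. Then $\exists x\,\forall y\,\Psi(x,y,z)$ is equivalent to a Boolean combination of sign conditions on $(ND)^{O(k_1k_2M)}$ polynomials in $z$, each of degree $(ND)^{O(k_1k_2)}$.
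\end{lemma}

\begin{lemma}\label{lem:dev}
Let $\mathcal H$ be a class of functions from a finite probability space to $[0,1]$, with at most $\Pi$ distinct restrictions to any $q$ points. If $\omega_1,\dots,\omega_q$ are independent random points, then
\[
\E\sup_{h\in\mathcal H}\Big|\frac1q\sum_{i=1}^qh(\omega_i)-\E h\Big|\le3\sqrt{\ln(2\Pi)/q}.
\]
\end{lemma}

We now define the best response of a variable. Let $v\in X$, $\tau\in X^{r-1}$, $x\in\R^d$ and $\xi\in(\R^d)^{r-1}$. For $j\in[r]$, insert $v$ into $\tau$ at position $j$, and evaluate the payoff of the resulting tuple at $\xi$ with $x$ inserted at position $j$. Let $g_{v,\tau}(x,\xi)\in[0,1]$ be the average of these $r$ numbers.

A {\em panel} is a list $(\tau_1,\dots,\tau_p)$ of tuples in $X^{r-1}$; its entries are our representatives. A {\em placement} of the panel is a list $(\xi_1,\dots,\xi_p)$ of elements of $(\R^d)^{r-1}$. Given these and a variable $v$, put
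\[
G(x)=\sum_{i=1}^pg_{v,\tau_i}(x,\xi_i).
\]
The value $G(x)$ is determined by the signs of $prt$ polynomials $Q_j$ in $x$ and the placement. We need to choose a maximizer of $G$ by a simple rule. Call $(x,w)\in\R^{d+1}$ {\em admissible} if for each $j$ either $Q_j=0$ or $wQ_j^2\ge1$. Every $x$ is part of an admissible pair, and the admissible pairs with a given sign vector form a closed set. Hence the admissible pairs in which $x$ maximizes $G$ form a non-empty closed set. Exactly one of them minimizes the {\em key}
\[
(|x|^2+w^2,\,x_1,\dots,x_d,\,w)
\]
in lexicographic order. Its first component $x$ is the {\em response} of $v$.

We will use $\ell$ panels at once. Their placements together form a point $z\in\R^M$, where $M=\ell p(r-1)d$. Write $\sigma_z(v,i)$ for the response of $v$ to the $i$th panel and its placement. The next lemma says that some placement gives a good assignment, and the one after it says that placements behave in few ways.

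\begin{lemma}\label{lem:hybrid}
Let $J$ be an $(r,d,t,D)$-instance on $[s]$ with the uniform distribution, and let $[s]=B_1\cup\dots\cup B_\ell$ be a partition. Choose $\ell$ independent uniformly random panels. One can choose $z$, depending on the panels, so that the assignment $y$ which gives each $a\in B_i$ the point $\sigma_z(a,i)$ satisfies
\[
\E\val_J(y)\ge\opt(J)-6r\sqrt{\frac{\ln(2(50prtD)^d)}{p}}-\frac32r^2\sum_{i=1}^\ell\Big(\frac{|B_i|}{s}\Big)^2.
\]
\end{lemma}

\begin{lemma}\label{lem:count}
Fix $\ell$ panels in an $(r,d,t,D)$-instance. For $\omega=((v_1,i_1),\dots,(v_r,i_r))\in(X\times[\ell])^r$ put
\[
h_z(\omega)=f_{(v_1,\dots,v_r)}\big(\sigma_z(v_1,i_1),\dots,\sigma_z(v_r,i_r)\big).
\]
The functions $h_z$, $z\in\R^M$, have at most $\Pi$ distinct restrictions to any $q$ points, where
\[
\ln\Pi=O\big(M\ln(2q)+rd^2M^2\ln(prdtD)\big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:csp}]
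Put $\ell=\lceil24r^2/\eps\rceil$ and $p=\lceil C_1r^2d\lambda/\eps^2\rceil$. The absolute constant $C_1$ is chosen so that the term with the square root in Lemma \ref{lem:hybrid} is at most $\eps/8$. Then $M=O(r^5d^2\lambda/\eps^3)$. We take $C$ large in terms of $C_1$.

Let $J$ be the sample given by $v_1,\dots,v_s$. Give each $a\in[s]$ an independent uniform label $i_a\in[\ell]$, and let $B_i$ be the set of indices with label $i$. Choose $\ell$ random panels of $J$, independently of everything else, and take $z$ and $y$ from Lemma \ref{lem:hybrid}. Since $\E\sum_i(|B_i|/s)^2\le1/\ell+1/s\le2/\ell$, we have
\begin{equation}\label{eq:hybrid}
\E\val_J(y)\ge\E\opt(J)-\eps/4.
\end{equation}

Replacing each index $a$ by $v_a$ turns the panels into panels of $I$, and the response of $a$ in $J$ equals that of $v_a$ in $I$. Thus $\val_J(y)$ is the average of $h_z$ over all $s^r$ tuples formed from the pairs $(v_a,i_a)$. Let $F(z)$ be the mean of $h_z$ when the $r$ variables are drawn from $\mu$ and the $r$ labels are uniform, all independently. Let $x_z$ be the random assignment that gives each $v\in X$ the point $\sigma_z(v,i)$, with an independent uniform $i$ for each $v$. Payoffs vanish on tuples that repeat a variable, so $F(z)$ is the expected value of $x_z$. In particular $F(z)\le\opt(I)$.

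Let $P\subseteq[s]$ be the set of indices that occur in the panels, so $|P|\le\ell pr\le s/2$. Condition on the panels and on the pairs $(v_a,i_a)$ with $a\in P$. This fixes the class $\{h_z\}$, and the other pairs remain independent. Let $H(z)$ be the average of $h_z$ over the tuples of $r$ distinct indices outside $P$. For the chosen $z$ we have
\[
|\val_J(y)-H(z)|\le(r|P|+r^2)/s\le\eps/8.
\]
Put $q=\lfloor s/(2r)\rfloor$. Then $H(z)$ is the mean, over all choices of $q$ disjoint tuples of this kind, of the average of $h_z$ on the chosen tuples. Each choice gives $q$ independent points. By Lemmas \ref{lem:dev} and \ref{lem:count},
\[
\E\sup_z|H(z)-F(z)|\le3\sqrt{\ln(2\Pi)/q}\le\eps/8,
\]
where we used $\ln\Pi=O(M\ln(2q)+r^{11}d^6\lambda^3/\eps^6)$ and the lower bound on $s$.

Restricting an optimal assignment of $I$ to the sample shows that $\E\opt(J)\ge\opt(I)-r^2/s$. Together with (\ref{eq:hybrid}) and the last two displays, this gives
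\begin{equation}\label{eq:chain}
\opt(I)-\eps/8\le\E\opt(J)\le\E F(z)+\eps/2\le\opt(I)+\eps/2.
\end{equation}
Changing one $v_a$ changes $\opt(J)$ by at most $r/s$. By McDiarmid's inequality, $\opt(J)$ is within $\eps/2$ of its mean with probability at least $1-2e^{-\eps^2s/(2r^2)}\ge9/10$. This proves item 1.

For item 2, take the least $s$ allowed in item 1 and find an optimal assignment of $J$. Compute $z$ from it as in the proof of Lemma \ref{lem:hybrid}, and output $x_z$. By (\ref{eq:chain}), its expected value is at least $\opt(I)-\eps$. Each point that we compute is defined by a first-order formula over $\R$ of bounded size, in terms of a bounded number of input coefficients. Here bounded means bounded in terms of $r,d,t,D,\eps$. By effective quantifier elimination \cite{Renegar,BPR}, the point is algebraic of bounded degree and can be found in a bounded multiple of $L^{O(1)}$ steps.
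\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{lem:hybrid}]
Let $y^0$ be an optimal assignment. For $i=1,\dots,\ell$, place the $i$th panel according to $y^{i-1}$. Obtain $y^i$ from $y^{i-1}$ by moving every $a\in B_i$ to its response to this placement. This defines $z$, and $y=y^\ell$.

Fix $i$ and condition on the first $i-1$ panels, which determine $y^{i-1}$. For $a\in[s]$ and a uniform $\tau\in[s]^{r-1}$, put
\[
\phi_a(x)=\E_\tau\,g_{a,\tau}\big(x,y^{i-1}(\tau)\big).
\]
By Lemma \ref{lem:warren}, the functions $\tau\mapsto g_{a,\tau}(x,y^{i-1}(\tau))$, $x\in\R^d$, have at most $(50prtD)^d$ restrictions to any $p$ points. The response of $a$ maximizes their average on the $i$th panel. Lemma \ref{lem:dev} therefore gives, for $a\in B_i$,
\begin{equation}\label{eq:erm}
\E\,\phi_a(y^i(a))\ge\phi_a(y^{i-1}(a))-6\sqrt{\ln(2(50prtD)^d)/p}.
\end{equation}

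For $e\in[s]^r$, let $\delta_j(e)$ be the change in $f_e$ when only its $j$th argument is switched from $y^{i-1}$ to $y^i$. For uniform $e$,
\[
\E_e\sum_{j=1}^r\delta_j(e)=\frac rs\sum_{a\in B_i}\big(\phi_a(y^i(a))-\phi_a(y^{i-1}(a))\big).
\]
Suppose $\kappa$ coordinates of $e$ lie in $B_i$. If $\kappa\le1$, the true change in $f_e$ equals $\sum_j\delta_j(e)$. Otherwise the two differ by at most $\kappa+1\le3\binom\kappa2$. Since $\E_e\binom\kappa2=\binom r2(|B_i|/s)^2$, we get from (\ref{eq:erm}) that the expected loss in step $i$ is at most
\[
\frac{|B_i|}{s}\cdot6r\sqrt{\ln(2(50prtD)^d)/p}+\frac32r^2\Big(\frac{|B_i|}{s}\Big)^2.
\]
Summing over $i$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:count}]
A pair $(x,w)$ is the one chosen in the definition of $\sigma_z(v,i)$ if and only if it is admissible and every admissible $(x',w')$ satisfies one of the following: $G(x')<G(x)$, or $G(x')=G(x)$ and the key of $(x,w)$ is at most that of $(x',w')$. The comparison of $G(x)$ with $G(x')$ is a Boolean function of signs. So this condition has the form $\forall(x',w')\,\Psi$, where $\Psi$ involves $O(prt+d)$ polynomials in $x,w,x',w',z$ of degree at most $2D+1$.

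Fix $\omega$ and one of the $t$ polynomials of its payoff. The statement that this polynomial is positive at the $r$ responses can be written as
\[
\exists(x_1,w_1,\dots,x_r,w_r)\ \forall(x',w')\ \Psi',
\]
and so can the statement that it is negative. Here $\Psi'$ involves $O(r(prt+d))$ polynomials, and the two blocks have $r(d+1)$ and $d+1$ variables. Put $\rho=rd^2\ln(prdtD)$. By Lemma \ref{lem:qe}, each such statement is determined by the signs of $e^{O(\rho M)}$ polynomials in $z$ of degree $e^{O(\rho)}$. The values of $h_z$ on $q$ points are determined by $2tq$ such statements. Lemma \ref{lem:warren} now gives $\Pi\le(2tq\,e^{O(\rho M)})^M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:apps}}

For item 1, let the variables be the rows and the columns. Let $\mu$ give mass $1/2$ to each of the two sets, uniformly within each. The pair (row $i$, column $j$) has payoff $1$ if $\langle u_i,v_j\rangle=A_{ij}$, and all other payoffs are $0$. This is a $(2,k,1,2)$-instance with $\opt(I)=\frac14(1-R_k(A)/mn)$. Apply Theorem \ref{thm:csp} with $\eps/4$.

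For item 2, let $\mu$ be uniform on $V(G)$. A pair of distinct vertices has payoff $1$ if the relation between their points agrees with $G$, and $0$ otherwise. If $\Delta$ is the edit distance from $G$ to $\mathcal P$, then $\opt(I)=1-1/n-2\Delta/n^2$. So Theorem \ref{thm:csp} gives the estimate.

Now let $\Delta\ge\eps n^2$. If $n<10/\eps$, the sample contains every vertex with probability at least $2/3$, so assume $n\ge10/\eps$. Let $\theta$ be the fraction of pairs $(a,a')$ with $v_a=v_{a'}$. Since $\E\theta\le1/n+1/s\le\eps/5$, we have $\theta<\eps$ with probability at least $4/5$. If $\theta<\eps$ and the sample spans a graph in $\mathcal P$, then $\opt(J)=1-\theta>\opt(I)+\eps$, which has probability at most $1/10$. Hence the sample spans a graph in $\mathcal P$ with probability at most $3/10$. \qed

\section{Multiplicative Approximation}\label{sec:mult}

Fix $k$ and $0<\eps\le1/10$, and put $N=m+n$. We may assume that $k<\min(m,n)$, so that $\log N\ge2$ (logarithms here are to base $2$). A {\em solution} is a pair $(U,V)$, where $U$ has rows $u_i\in\R^k$ and $V$ has columns $v_j\in\R^k$. Its cost is $\cost(U,V)=\|A-UV\|_0$. We write $A_j$ for the $j$th column of $A$.

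A quantity is {\em bounded} if it is at most a computable function of $k$ and $\eps$. An algorithm is {\em fast} if it performs $mn(\log N)^c$ operations, and an event has {\em fair probability} if its probability is at least $(\log N)^{-c}$, in both cases with $c$ bounded. To {\em guess} an object is to choose it uniformly at random from the stated range.

Our first lemma fits one row or column when the other side is fixed. We will need its guarantee in the form of a difference.

\begin{lemma}\label{lem:reg}
Let $v_1,\dots,v_n\in\R^k$ and $a_1,\dots,a_n\in\R$, where $n\le N$, and let $0<\delta<1$. Put
\[
c(u)=|\{j:\langle u,v_j\rangle\ne a_j\}|,\qquad S(w)=\{j:\langle w,v_j\rangle\ne0\}.
\]
With $n(\log N)^{O_{k,\delta}(1)}$ operations one can find $\hat u$ such that, with probability at least $1-N^{-3}$,
\[
c(\hat u)\le c(u)+\delta|S(\hat u-u)|\qquad\text{for all }u\in\R^k.
\]
In that case $c(\hat u)\le\frac{1+\delta}{1-\delta}\min_uc(u)$. The vector $\hat u$ is the least-norm solution of at most $k$ of the equations $\langle u,v_j\rangle=a_j$.
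\end{lemma}

We will apply this lemma at most $(k+2)N\le N^2$ times in one run, so its failures cost only a constant factor in the probability of success. We ignore them from now on. The following simple fact is used twice.

\begin{lemma}\label{lem:peel}
Consider a finite list of vectors in $\R^k$, a subspace $W^-$, and numbers $K\ge2$ and $x_0>0$. There are a subspace $W\supseteq W^-$ and a number $x\in[x_0,K^kx_0]$ such that at most $x$ of the vectors lie outside $W$, while more than $Kx$ of them lie outside every subspace $W'$ with $W^-\subseteq W'\subsetneq W$.
\end{lemma}

\begin{proof}
Start with $(W,x)=(\R^k,x_0)$. As long as some $W'$ violates the second condition, replace $(W,x)$ by $(W',Kx)$. The dimension drops each time, so there are at most $k$ steps.
\end{proof}

\begin{definition}
A {\em layering} of the columns is a partition $[n]=J_0\cup J_1\cup\dots\cup J_h$ with $h\le k$, in which $J_1,\dots,J_h$ are non-empty and $|J_{b+1}|\le|J_b|/2$ for $1\le b<h$. We say that $V$ is {\em $\gamma$-spread} on it if there are subspaces $\{0\}=W_0\subseteq W_1\subseteq\dots\subseteq W_h$ with the following properties.
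\begin{enumerate}
\item $v_j\in W_b$ for all $j\in J_b$.
\item If $b\ge1$ and $W_{b-1}\subseteq W'\subsetneq W_b$, then $v_j\notin W'$ for more than $\gamma|J_b|$ indices $j\in J_b$.
\end{enumerate}
The same terms apply to the rows and $U$.
\end{definition}

Induction on $b$ shows that if we discard at most a $\gamma$-fraction of each layer, then the remaining vectors of $J_1\cup\dots\cup J_b$ still span $W_b$. So they can serve as representatives for the discarded ones. The two main steps of the proof are finding layerings and using them.

\begin{lemma}\label{lem:layers}
There are $\gamma>0$, with $1/\gamma$ bounded, and a fast randomized algorithm that reads $A$ and has the following property. For every solution $(U,V)$, with fair probability the algorithm outputs a layering of the columns on which some $V^+$ with $\cost(U,V^+)\le(1+\eps)\cost(U,V)$ is $\gamma$-spread.
\end{lemma}

\begin{lemma}\label{lem:core}
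Let $\gamma$ be as in Lemma \ref{lem:layers}. There is a fast randomized algorithm that reads $A$, layerings of its rows and columns, and an integer $T\ge1$, and has the following property. Suppose that $\cost(U,V)\le T$ and that $U$ and $V$ are $\gamma$-spread on these layerings. Then with fair probability the algorithm outputs a solution of cost at most $\cost(U,V)+O(\eps T)$, where the implied constant is absolute.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $R_k(A)=0$ is detected and solved by $k+1$ rounds of Gaussian elimination. Otherwise, start from an optimal solution and apply Lemma \ref{lem:layers} to the columns and then to the rows. The second application does not change the column vectors. So with fair probability we obtain layerings on which both factors of some solution $(U,V)$ are $\gamma$-spread, where $\cost(U,V)\le(1+\eps)^2R_k(A)$. Guess a power of two $T\le2mn$ with $\cost(U,V)\le T<2\cost(U,V)$, and apply Lemma \ref{lem:core}. With fair probability the output has cost at most $(1+O(\eps))R_k(A)$.

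Repeat this $(\log N)^c$ times, for a large enough bounded $c$, and return the cheapest solution. The whole algorithm is fast. Since $c\ln\log N\le c^2+(\ln\log N)^2$, it performs $f(k,\eps)(mn)^{1+o(1)}$ operations.

It remains to bound the cost of an operation. The vectors that we compute come from Theorem \ref{thm:csp}, followed by two rounds of Lemma \ref{lem:reg}, in which each new vector is determined by at most $k$ old ones. Hence each has a first-order definition of bounded size in terms of boundedly many entries of $A$. Each test that we perform involves boundedly many such vectors. As before, it takes a bounded multiple of $(L+\log N)^{O(1)}$ steps. Rescaling $\eps$ completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:reg}}

Equations with $v_j=0$ play no role, so discard them. Go over the other vectors, and put each into the first of the sets $Z_1,Z_2,\dots$ (initially empty) whose span does not contain it. Each $Z_i$ is linearly independent, and the spans are nested at all times, with that of $Z_1$ the largest. So each insertion can be done by binary search. If $v_j\in Z_i$ and $j\in S(w)$, then $w$ is orthogonal to none of the spans of $Z_1,\dots,Z_i$. Hence $|S(w)|\ge i$.

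Let $\rho=C_2k\delta^{-2}\ln N$, for a large absolute constant $C_2$. Keep each equation $j$ independently with probability $\pi_j=\min(1,\rho/i)$, where $v_j\in Z_i$, and give it weight $1/\pi_j$. Let $\hat c(u)$ be the total weight of the kept equations that $u$ violates.

Fix $u,u'$, and put $S=S(u'-u)$. Then $c(u')-c(u)$ is a sum over $j\in S$ of terms in $\{0,\pm1\}$, and $\hat c(u')-\hat c(u)$ is an unbiased estimate of it. Each term with $\pi_j<1$ has weight at most $|S|/\rho$, so the variance is at most $|S|^2/\rho$. By Bernstein's inequality, the error exceeds $\delta|S|$ with probability at most $2e^{-\delta^2\rho/3}$. This event depends on $(u,u')$ only through the signs of $3n$ affine functions of $2k$ variables. By Lemma \ref{lem:warren} there are at most $(150n)^{2k}$ cases. So with probability at least $1-N^{-3}/2$, the error is at most $\delta|S|$ for all $u,u'$. In that case any minimizer $\hat u$ of $\hat c$ satisfies the first inequality. The second follows because $|S(\hat u-u)|\le c(\hat u)+c(u)$.

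By Chernoff's inequality, with probability at least $1-N^{-3}/2$ we keep $O(k\rho\log N)$ equations; otherwise we stop and return $0$. The kept equations satisfied by a minimizer of $\hat c$ are implied by at most $k$ linearly independent ones among them. So we find a minimizer by trying the least-norm solution of each such subsystem. \qed

\subsection{Proof of Lemma \ref{lem:layers}}

Let $1/\beta=\lceil14k/\eps\rceil$, $K=6k/\beta$ and $\gamma=\beta/(12K^k)$. Put $e_j=\|A_j-Uv_j\|_0$ and $T=\sum_je_j=\cost(U,V)$. Throughout this proof $v_j$ is the original vector of column $j$, and $v_j^+=v_j$ unless we say otherwise.

We work in stages $b=0,1,\dots$. Stage $b$ starts with a set $C_b$ of columns that have no layer yet, where $C_0=[n]$. It has two steps. We describe the right choices, which depend on $(U,V)$, and say how the algorithm guesses them. The algorithm gives up if its guesses do not produce a layering.

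\paragraph{Step 1: choosing representatives.}
We define a subspace $W_b$ and a set of representative columns whose vectors form a basis of $W_b$. For $b=0$ we take $W_0=\{0\}$ and no representatives.

For $b\ge1$, Step 2 of the previous stage ensures that more than $\beta|C_b|/2$ of the vectors of $C_b$ lie outside $W_{b-1}$. Apply Lemma \ref{lem:peel} to the vectors of $C_b$, with $W^-=W_{b-1}$ and $x_0=2\gamma|C_b|$. We get a subspace $W_b$ and a number $x_b$ with
\begin{equation}\label{eq:xb}
2\gamma|C_b|\le x_b\le\beta|C_b|/6.
\end{equation}
In particular $W_b\ne W_{b-1}$.

The algorithm guesses $\dim W_b$ and adds new representatives one at a time. Suppose that the current ones span $W'\subsetneq W_b$. More than $Kx_b$ columns of $C_b$ have $v_j\notin W'$. At most $x_b$ of them have $v_j\notin W_b$, and at most $Kx_b/4$ have $e_j>4T/(Kx_b)$. So a random column of $C_b$ satisfies
\[
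v_j\in W_b\setminus W'\qquad\text{and}\qquad e_j\le4T/(Kx_b)
\]
with probability at least $\gamma$. We take such a column as the next representative.

Let $\nu$ be the sum of $e_j$ over all the representatives so far, and let $O_b=\{j\in C_b:v_j\notin W_b\}$. We will see in (\ref{eq:shrink}) that $x_1\ge x_2\ge\cdots$. Since $|O_b|\le x_b$ for $b\ge1$, and $\nu=0$ for $b=0$, we get
\begin{equation}\label{eq:noise}
\nu|O_b|\le4kT/K\le\beta T.
\end{equation}

\paragraph{Step 2: cutting off a layer.}
For each $j\in C_b$, consider the Hamming distance from $A_j$ to the span of the representative columns of $A$. Lemma \ref{lem:reg} with $\delta=1/3$ gives a number $d_j$ between this distance and twice this distance. Each representative column $A_{j'}$ agrees with $Uv_{j'}$ outside $e_{j'}$ rows. Therefore:
\begin{enumerate}
\item[(a)] If $v_j\in W_b$, then $d_j\le2(e_j+\nu)$.
\item[(b)] For every $j\in C_b$ there is $v\in W_b$ with $\|A_j-Uv\|_0\le d_j+\nu$.
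\end{enumerate}

Sort $C_b$ by non-increasing $d_j$. Let $y$ be the greatest length of an initial segment in which more than a $\beta$-fraction of the columns lie in $O_b$, with $y=0$ if there is none. If $y=0$, put $C_{b+1}=\emptyset$. Otherwise round $y$ up to a power of two, and let $C_{b+1}$ be the initial segment of that length (or all of $C_b$, if it is shorter). The algorithm guesses among these $O(\log N)$ options. Put $J_b=C_b\setminus C_{b+1}$, and stop if $C_{b+1}$ is empty.

If $C_{b+1}$ is non-empty, then $|O_b\cap C_{b+1}|>\beta y\ge\beta|C_{b+1}|/2$, as Step 1 requires. By (\ref{eq:xb}), for $b\ge1$ we also get
\begin{equation}\label{eq:shrink}
|C_{b+1}|\le2x_b/\beta\le|C_b|/3,\qquad\text{and hence}\qquad x_{b+1}\le x_b/3.
\end{equation}

For each $j\in O_b\cap J_b$, let $v_j^+$ be the vector given by (b). We bound the cost of these changes. Put $q=1/\beta-1$. If the $i$th column of $O_b$ lies in $J_b$, then its position exceeds $y$, and so it is at least $i/\beta$. Thus at least $iq$ columns of $C_b\setminus O_b$ precede it. Charge it to those numbered $(i-1)q+1,\dots,iq$ among them. Its value $d_j$ is at most the average of theirs, and no column is charged twice. By (a), (b) and (\ref{eq:noise}), the cost increases by at most
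\[
\sum_{j\in O_b\cap J_b}(d_j+\nu)\le\frac{2T}q+3\nu|O_b|\le7\beta T.
\]

\paragraph{The outcome.}
The dimension of $W_b$ grows at each stage, and $O_b$ is empty once $W_b=\R^k$. So the last stage $h$ is at most $k$, and the total increase in cost is at most $7(k+1)\beta T\le\eps T$. By (\ref{eq:shrink}), the sets $J_b$ form a layering. Also $v_j^+\in W_b$ for $j\in J_b$.

Finally, let $b\ge1$ and $W_{b-1}\subseteq W'\subsetneq W_b$. More than $Kx_b$ columns of $C_b$ have $v_j\notin W'$, and at most $x_b+2x_b/\beta\le Kx_b/2$ of them lie in $O_b\cup C_{b+1}$. The others lie in $J_b$ and kept their vectors, and there are more than $Kx_b/2\ge\gamma|J_b|$ of them. So $V^+$ is $\gamma$-spread. We made a bounded number of guesses, each right with fair probability. \qed

\subsection{Proof of Lemma \ref{lem:core}}

Let the layerings be $I_0,\dots,I_g$ and $J_0,\dots,J_h$. The vectors of $(U,V)$ vanish on $I_0$ and $J_0$, and we let ours vanish there too. The errors in these rows and columns are then the same for both solutions, so we delete them. If nothing remains, we are done. Put $m_a=|I_a|$ and $n_b=|J_b|$ for $a,b\ge1$, and call $I_a\times J_b$ a {\em block}.

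Let $K=\lceil12/\eps\rceil+2$. For $\Lambda\ge1$ define
\[
\zeta=\min\Big(\gamma,\frac{\eps}{k^2\Lambda}\Big),\qquad
\theta=\frac{\zeta}{2K^{k^2}},\qquad
\eta=\Big(\frac{\theta}{2k^2}\Big)^2,\qquad
H=\frac3\eta,\qquad
\Lambda^+=\frac H\eps.
\]
Note that $\Lambda^+>H\ge\Lambda$. Start from $\Lambda=1$ and iterate the map $\Lambda\mapsto\Lambda^+$. There are at most $k^2$ blocks, so one of the first $k^2+1$ values of $\Lambda$ has the following property: every block is either {\em small}, meaning $m_an_b\le\Lambda T$, or {\em large}, meaning $m_an_b\ge\Lambda^+T$. Fix this $\Lambda$, which is bounded. If $I_a\times J_b$ is large, then so is $I_{a'}\times J_{b'}$ for all $a'\le a$ and $b'\le b$.

\paragraph{Step 1: an additive approximation.}
Give weight $1$ to each entry of a small block, and weight $HT/(m_an_b)\le\eps$ to each entry of a large block $I_a\times J_b$. Every block has total weight at most $HT$. Let $\Phi$ denote the total weight of the entries on which a solution differs from $A$.

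Minimizing $\Phi$ is a $(2,k,1,2)$-instance. Let $\mu$ give mass $1/(g+h)$ to each layer, uniformly within it. For $(i,j)\in I_a\times J_b$, let the payoff be $m_an_b/(HT)$ times the weight of $(i,j)$ if $\langle u_i,v_j\rangle=A_{ij}$, and $0$ otherwise. All other pairs have payoff $0$. The value of an assignment is then a constant minus $\Phi/((g+h)^2HT)$. Apply item 2 of Theorem \ref{thm:csp} with error $\eps/(8k^2H)$. By Markov's inequality, with probability at least $1/2$ we obtain $(U',V')$ with
\[
\Phi(U',V')\le\Phi(U,V)+\eps T\le2T.
\]
Write $B=UV$ and $B'=U'V'$, and let $\cost_{\rm s}$ count errors in the small blocks only. The large blocks contribute at most $\eps T$ to $\Phi(U,V)$, so
\begin{equation}\label{eq:small}
\cost_{\rm s}(U',V')\le\cost_{\rm s}(U,V)+2\eps T.
\end{equation}

In a large block, $B'$ differs from $A$ on at most a $2/H$-fraction of the entries, and $B$ on at most a $1/H$-fraction. So the restriction of $B'-B$ to this block has at most $\eta m_an_b$ non-zero entries, and its rank is at most $2k$. Call a row {\em bad} if it contains more than $\sqrt\eta\,n_b$ of these entries. There are at most $\sqrt\eta\,m_a$ such rows. The other rows of the block are spanned by at most $2k$ of them, so they are all supported on a common set of at most $2k\sqrt\eta\,n_b$ columns. Call these columns {\em bad}. After doing this for every large block, at most a $\theta$-fraction of each layer is bad, and
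\begin{equation}\label{eq:exact}
B'_{ij}=B_{ij}\quad\text{whenever $(i,j)$ lies in a large block and neither $i$ nor $j$ is bad.}
\end{equation}
The algorithm does not know which rows and columns are bad.

\paragraph{Step 2: trimming $V'$.}
Put $W'_0=\{0\}$. For $b=1,\dots,h$, apply Lemma \ref{lem:peel} to the vectors $v'_j$, $j\in J_b$, with $W^-=W'_{b-1}$ and $x_0=\theta K^{k(h-b)}n_b$. We get subspaces $W'_b$ and numbers $x_b$ with
\[
\zeta/2\ge x_1/n_1\ge x_2/n_2\ge\dots\ge x_h/n_h\ge\theta.
\]
The algorithm guesses $\dim W'_b$, and extends a basis of $W'_{b-1}$ to one of $W'_b$ by random vectors $v'_j$ with $j\in J_b$. Each choice is right with probability at least $(K-1)x_b/n_b\ge\theta$.

For $j\in J_b$, put $\tilde v_j=v'_j$ if $v'_j\in W'_b$. Otherwise put $\tilde v_j=0$ and call $j$ bad as well. Rows and columns that are not bad are {\em good}. Now $J_b$ has at most $2x_b\le\zeta n_b$ bad columns. Since the layer sizes decrease geometrically,
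\begin{equation}\label{eq:bad}
J_b\cup\dots\cup J_h\ \text{ contains at most $4x_b$ bad columns.}
\end{equation}

\paragraph{Step 3: rebuilding from representatives.}
This step belongs to the analysis only. Since $U$ is $\gamma$-spread and $\zeta\le\gamma$, for each $i\in I_a$ we can write $u_i=\sum_{i'}\alpha_{ii'}u_{i'}$, where $i'$ ranges over the good rows of $I_1\cup\dots\cup I_a$. For good $i$ we use the trivial expression $u_i=u_i$. In the same way, for $j\in J_b$ write $v_j=\sum_{j'}\kappa_{jj'}v_{j'}$ in terms of the good columns of $J_1\cup\dots\cup J_b$. Use the same coefficients to define
\[
u''_i=\sum_{i'}\alpha_{ii'}u'_{i'},\qquad v''_j=\sum_{j'}\kappa_{jj'}v'_{j'}.
\]
Then $v''_j\in W'_b$ for $j\in J_b$, and $v''_j=\tilde v_j=v'_j$ for good $j$.

If $(i,j)$ lies in a large block, then so does every pair $(i',j')$ in these sums. By (\ref{eq:exact}),
\[
\langle u''_i,v''_j\rangle=\sum_{i',j'}\alpha_{ii'}\kappa_{jj'}B'_{i'j'}=\sum_{i',j'}\alpha_{ii'}\kappa_{jj'}B_{i'j'}=B_{ij}.
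\]
So $U''V''$ equals $B$ on all the large blocks. In the small blocks it equals $B'$ outside the bad rows and columns, and these contain at most $2k^2\zeta\Lambda T\le2\eps T$ entries of small blocks. With (\ref{eq:small}), this gives
\begin{equation}\label{eq:rebuilt}
\cost(U'',V'')\le\cost(U,V)+4\eps T.
\end{equation}

\paragraph{Step 4: fitting the rows and then the columns.}
For each row $i$, apply Lemma \ref{lem:reg} with $\delta=\eps$ to the equations $\langle u,\tilde v_j\rangle=A_{ij}$, and let $\hat u_i$ be the result. We claim that $\hat u_i$ also does well against the unknown $V''$. Let $\tilde c$ and $c''$ count the errors in row $i$ against $\tilde V$ and $V''$ respectively. The claim is that
\begin{equation}\label{eq:row}
c''(\hat u_i)\le\frac{1+2\eps}{1-2\eps}\,c''(u''_i).
\end{equation}

Put $w=\hat u_i-u''_i$, and let
\[
\tilde S=\{j:\langle w,\tilde v_j\rangle\ne0\},\qquad S''=\{j:\langle w,v''_j\rangle\ne0\}.
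\]
If $w$ is orthogonal to $W'_h$, then $c''(\hat u_i)=c''(u''_i)$ and we are done. Otherwise let $b$ be the least index for which $w$ is not orthogonal to $W'_b$. Both $\tilde S$ and $S''$ are contained in $J_b\cup\dots\cup J_h$. We have $W'_{b-1}\subseteq W'_b\cap w^\perp\subsetneq W'_b$, so more than $Kx_b$ of the vectors $v'_j$, $j\in J_b$, lie outside $W'_b\cap w^\perp$. The good ones among them belong to $S''$. Hence
\[
|S''|\ge(K-2)x_b\ge12x_b/\eps.
\]

The differences $c''(\hat u_i)-c''(u''_i)$ and $\tilde c(\hat u_i)-\tilde c(u''_i)$ are sums over the columns of terms in $\{0,\pm1\}$. These terms vanish on $J_1\cup\dots\cup J_{b-1}$, and they agree on the good columns. By (\ref{eq:bad}), the two sums differ by at most $8x_b$, and $|\tilde S|\le|S''|+4x_b$. So Lemma \ref{lem:reg} gives
\[
c''(\hat u_i)-c''(u''_i)\le\eps|\tilde S|+8x_b\le\eps|S''|+12x_b\le2\eps|S''|\le2\eps\big(c''(\hat u_i)+c''(u''_i)\big),
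\]
which proves (\ref{eq:row}).

Finally, fix $\hat U$ and apply Lemma \ref{lem:reg} with $\delta=\eps$ to each column, obtaining $\hat V$. By (\ref{eq:row}) and (\ref{eq:rebuilt}),
\[
\cost(\hat U,\hat V)\le\frac{1+\eps}{1-\eps}\cost(\hat U,V'')\le\frac{1+\eps}{1-\eps}\cdot\frac{1+2\eps}{1-2\eps}\big(\cost(U,V)+4\eps T\big)=\cost(U,V)+O(\eps T).
\]
Steps 1, 2 and 4 are fast, and they all succeed with fair probability. \qed

\end{document}
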